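\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\newcommand\isbydef{\stackrel{\text{\tiny def}}{=}}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
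\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{void}[subsubsection]{}

\begin{document}

\title{Ordinary Reduction of $t$-Motifs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue for $t$-motifs of Serre's conjecture on ordinary
primes, in every rank and weight and over every finitely generated field
of generic characteristic. We show that the Newton polygon at almost every
closed point is determined by the class of its Frobenius in the group of
components of the $t$-motivic Galois group, with a power saving in the
number of exceptions.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field with $q$ elements, $K$ a finitely generated extension
of $k$ of transcendence degree $e$, and $\theta\in K$ an element
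transcendental over $k$. Put $z=t-\theta$ and let $\tau$ be the
endomorphism of $K(t)$ that fixes $t$ and is the $q$-th power map on $K$.
A $t$-motif over $K$, in the sense of Anderson \cite{Anderson} as relaxed
by Taelman \cite{Taelman}, amounts to a free $K[t]$-module $M$ of finite
rank $r$ with a $\tau$-semi-linear operator $\sigma$ on $M\otimes K(t)$
whose matrix $S$ lies in $\GL_r(K[t,z^{-1}])$. Choose a model $X=\Spec A$
of $K$ with $\theta\in A$ and $S\in\GL_r(A[t,z^{-1}])$. One attaches to $M$
\begin{enumerate}
\item[i.] a \emph{Hodge polygon}, whose slopes are the exponents of the
 elementary divisors of $S$ over $K[[z]]$;
\item[ii.] for every closed point $x\in X$, of degree $d$ say, a
 \emph{Newton polygon}, whose slopes are the orders at $t=\theta(x)$ of
 the eigenvalues of the Frobenius $\sigma^d$ on the reduction of $M$ at
 $x$, divided by $[k(x):k(\theta(x))]$.
\end{enumerate}
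When the two agree $M$ is said to be \emph{ordinary} at $x$.

A conjecture attributed to Serre predicts that an abelian variety, or more
generally a pure motif, over a number field becomes ordinary at a set of
primes of density one after a finite extension (\emph{see}
\cite[\S 7]{Pink98} for abelian varieties). This is known for elliptic
curves, abelian surfaces \cite{Ogus}, K3 surfaces \cite{BZ} and some other
families, and in several cases so is the density over the original field
\cite{Sawin,CLMPT,CanLin}. The usual argument observes that a trace of
Frobenius which is divisible by $p$ and obeys the Weil bound has very few
possible values. It fails in large weight: density one is open already for
Ramanujan's $\Delta$. Over function fields, Pink \cite{Pink97} has
determined the density of each reduction type for Drinfeld modules. But
$t$-motifs come in arbitrarily large weight, and there the same obstacle
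appears.

In this paper we show that the conjecture holds for $t$-motifs, with a
power saving. Let $G$ be the $t$-motivic Galois group of $M$. Its group of
components is the Galois group of a finite extension $K'/K$; for
analytically trivial $M$ this is the main result of \cite{Taelman}. We
prove that there is a $\delta>0$, depending only on $r$ and $e$, with the
following properties. (\S\ref{mainsec})
\begin{enumerate}
\item[i.] \emph{If $M$ is semisimple and its endomorphism algebra is
 separable over $k(t)$, then over $K'$ it is ordinary at all but
 $O(q^{(e-\delta)d})$ closed points of degree $d$.}
\item[ii.] \emph{For every $M$, and over $K$ itself, the Newton polygon at
 all but $O(q^{(e-\delta)d})$ closed points $x$ of degree $d$ is given by
 the average of the Hodge cocharacter under the Frobenius of $x$ in
 $\Gal(K'/K)$.}
\end{enumerate}
Neither hypothesis in the first statement can be dropped. Under these
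hypotheses the second statement gives the exact density of the ordinary
points over $K$. No purity or analytic triviality is assumed anywhere.

The failure of ordinarity at $x$ is a congruence on the Frobenius of $x$
modulo the characteristic of $x$. (\S\ref{groupsec} and \S\ref{hassesec})
Since the modulus moves with $x$, the Chebotarev theorem does not apply.
Our main tool is a substitute for it: \emph{Frobenius matrices, each taken
modulo its own characteristic, rarely lie on a subvariety of smaller
dimension than the motivic Galois group allows.} (\S\ref{countsec})

This is proved by the method of Stepanov \cite{Stepanov,Bombieri}, which
Heath-Brown \cite{HB} has applied in a similar spirit to a truncated
logarithm. Two observations make the method available here. The product
$S\,\tau(S)\cdots\tau^{n-1}(S)$ is a truncated solution of a Mahler
equation, so its Taylor coefficients are controlled by its first few
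factors. And the moving value of $t$ can be replaced by the function
$\theta^{q^n}$, which is constant to very high order. The auxiliary
function is shown to be non-zero by a zero estimate of the kind proved by
Nishioka \cite{Nishioka} and Zorin \cite{Zorin}, following Nesterenko. We
need only a crude form and prove it directly. (\S\ref{zerosec}) No attempt
is made to optimise $\delta$.

\subsection{Notation}
We write $k_d$ for the extension of $k$ of degree $d$ and $K^a$ for an
algebraic closure of $K$. On column vectors $\sigma(v)=S\tau(v)$, so that
$\sigma^n$ has matrix
\[ S_n\isbydef S\,\tau(S)\cdots\tau^{n-1}(S). \]
A point $x\in X(k_d)$ is called \emph{primitive} if $\theta(x)$ generates
$k_d$ over $k$. Its Frobenius matrix factors as
\[ S_d(x)=S(x)\,U_x\quad\text{with}\quad U_x\isbydef\tau(S_{d-1})(x). \]
For primitive $x$ the matrix $U_x$ is regular and invertible at
$t=\theta(x)$, and we denote its value there by $\bar U_x\in\GL_r(k_d)$.

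The polygon with slopes $s_1\leq\cdots\leq s_r$ is the function
$i\mapsto s_1+\cdots+s_i$; we count $r$ among its vertices. The letter $c$
denotes a positive constant, not always the same. It may depend on $M$, on
$X$ and on choices made once and for all, as may the implied constants.

\section{The {\it t}-Motivic Galois Group and its Torsor}\label{groupsec}

\subsection{Adjoining Constant Objects}

It is convenient to enlarge the category of $t$-motifs slightly. Let
$R=K\otimes_k k(t)$, a localisation of $K[t]$. Let $\cM$ be the category of
free $R$-modules $L$ of finite rank with a semi-linear operator $\sigma$
on $L\otimes_R K(t)$ whose matrix is invertible over $R[z^{-1}]$. Call an
object \emph{constant} if on some basis this matrix has entries in $k(t)$.
The following is a variant of \cite[\S 3.1]{Taelman}.

\begin{lemma}\label{generic}
The functor $L\mapsto L\otimes_RK(t)$ from $\cM$ to
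$K(t)[\sigma]$-modules is fully faithful, and its essential image is
closed under sub-quotients.
\end{lemma}

\begin{proof}
A morphism of $K(t)[\sigma]$-modules is a matrix $F$ over $K(t)$ with
$FS'=S''\tau(F)$, where $S'$ and $S''$ are the matrices of $\sigma$. Let
$a\in K^a$ be transcendental over $k$. If $a\neq\theta$ then $F$ has a
pole at $a$ precisely when $\tau(F)$ has one, that is, when $F$ has a pole
at $a^{1/q}$. In the sequence $(a^{q^i})_{i\in\ZZ}$ this equivalence fails
for at most one pair of neighbours, so a pole at $a$ would produce
infinitely many poles. Thus all poles of $F$ are algebraic over $k$, and
$F$ has entries in $R$.

If $V\subset L\otimes K(t)$ is a $\sigma$-stable subspace, choose a basis
of $L$ extending a basis of $L\cap V$. The matrix of $\sigma$ is then
block triangular, and its diagonal blocks are invertible over $R[z^{-1}]$.
\end{proof}

Hence $\cM$ is a Tannakian category over $K(t)^\tau=k(t)$, and extension
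of scalars to any non-zero $R$-algebra is a fibre functor. The $t$-motifs
up to isogeny form a full subcategory, which is closed under sub-quotients
by the same argument over $K[t]$. We write $\langle L\rangle$ for the
Tannakian subcategory generated by $L$.

\subsection{Two Fibre Functors}

\begin{void}\label{torsor}
Let $\Lambda\supset R$ be the local ring of $K[t]$ at $z$. Its residue
field is $K$. Consider the fibre functors
$\omega_0(L)=L\otimes_R\Lambda$ and $\omega_1(L)=L\otimes_{R,\tau}\Lambda$,
and put
\[ G(L)\isbydef\Aut^\otimes(\omega_0|_{\langle L\rangle}),\qquad
 \cT(L)\isbydef\Isom^\otimes(\omega_0|_{\langle L\rangle},
 \omega_1|_{\langle L\rangle}). \]
We use the standard facts on Tannakian categories \cite{DM,Deligne}. Any
two fibre functors on $\langle L\rangle$ are locally isomorphic for the
flat topology, and there exists one over an algebraic closure of $k(t)$.
So $\cT(L)$ is a right torsor under $G(L)$. A basis of $L$ identifies
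$\cT(L)$ with the closed subscheme of the general linear group over
$\Lambda$ consisting of the matrices that carry $\omega_0(L')$ into
$\omega_1(L')$, for every sub-object $L'$ of a direct sum of tensor
products of copies of $L$ and $L^\vee$. We denote its special fibre by
$\cT(L)_K$.

Over $K(t)$ the matrix of $\sigma$ defines an isomorphism
$\omega_1\to\omega_0$ of fibre functors.
\end{void}

\begin{void}
Finitely many elements of $\Lambda$ can be specialised at all $x\in X(k_d)$
in a dense open subset of $X$, giving elements of $k_d(t)$ that are
regular at $\theta(x)$. Here and below, open subsets are defined over $k$
and do not depend on $d$. In particular the matrices $U_x$ and $\bar U_x$
make sense for every object $L$ with a basis and all primitive $x$ in a
dense open subset.
\end{void}

\begin{lemma}\label{special}
Let $Q\in\Lambda[Y,(\det Y)^{-1}]$ vanish on $\cT(L)$. Then $Q(x,U_x)=0$
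for all primitive $x$ in a dense open subset of $X$. Consequently the same
holds for an equation of $\cT(L)_K$ and the points $(x,\bar U_x)$.
\end{lemma}

\begin{proof}
The ideal of $\cT(L)$ is generated by the conditions imposed by finitely
many sub-objects $L'$. If $L'$ is spanned by the columns of a matrix $F$,
then $\omega_0(L')$ and $\omega_1(L')$ are spanned by those of $F$ and
$\tau(F)$. The stability of $L'$ under $\sigma$ is a matrix identity that
holds over a dense open subset. Iterating it, we see that $U_x$ carries
the span of $\tau^d(F)(x)$ into that of $\tau(F)(x)$. But
$\tau^d(F)(x)=F(x)$.
\end{proof}

\subsection{Components}

From now on $M$ is a fixed $t$-motif, $G=G(M)$ and $\cT=\cT(M)$. Let
$\lambda$ be a prime of $k[t]$ and $H_\lambda$ the $\lambda$-adic
realisation \cite[\S 6.1]{Taelman}. We need the following result of
Stalder \cite{Stalder}, which builds on work of Taguchi and Tamagawa.

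\begin{theorem}\label{stalder}
The group $\Aut^\otimes(H_\lambda|_{\langle M\rangle})$ is the Zariski
closure of the image of the absolute Galois group of $K$ in
$\GL(H_\lambda(M))$. Its identity component is reductive if $M$ is
semisimple and has a separable endomorphism algebra.\qed
\end{theorem}

\begin{void}\label{labels}
Since $G$ is a form of this Zariski closure, $G$ and $\cT$ are smooth over
$\Lambda$. The group of components of the closure is a finite quotient
$\Pi=\Gal(K'/K)$ of the Galois group, with $K'\subset K^a$.

Consider the Artin $t$-motif $M'=(K'[t],\tau)$, whose realisation is the
regular representation of $\Pi$. By the Theorem, $G(M\oplus M')=G$ and
$G(M')=G/G^\circ$. The multiplication of $K'$ and the action of $\Pi$ are
given by morphisms of $t$-motifs. Comparing orders, $G(M')$ is therefore
the scheme of all $\Pi$-equivariant automorphisms of the $\Lambda$-algebra
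$K'\otimes_K\Lambda$. This is the twist of the set $\Pi$ by conjugation:
over $K'\otimes_K\Lambda$ its points are labelled by the elements of
$\Pi$, and over $\Lambda$ its connected components are labelled by the
conjugacy classes $[\gamma]$.

The matrix of $\sigma$ on $M'$ is invertible over $\Lambda$, so composing
with it identifies $\cT(M')$ with $G(M')$. The fibres of
$\cT=\cT(M\oplus M')\to\cT(M')$ are torsors under $G^\circ$. We obtain a
decomposition
\[ \cT=\coprod_{[\gamma]}\cT_{[\gamma]} \]
into smooth connected $\Lambda$-schemes with irreducible special fibres.
On the reduction of $M'$ at $x\in X(k_d)$ the operator $\sigma^d$ is the
$q^d$-th power map. Hence, for primitive $x$ in a dense open subset, the
idempotent of $\cT_{[\gamma]}$ takes the value $1$ at $(x,U_x)$ if
$[\gamma]$ is the Frobenius class of $x$, and the value $0$ if not.
\end{void}

\subsection{The Geometric Part}

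For a constant object $N$ let $H_N$ be the kernel of
$G(M\oplus N)\to G(N)$. It acts faithfully on $M$, so it is a closed
subgroup of $G$. As $H_{N\oplus N'}\subset H_N\cap H_{N'}$, there is a
smallest one among these subgroups.

\begin{definition}
The \emph{geometric part} $H$ of $G$ is the smallest of the groups $H_N$.
We denote by $h$ the common dimension of its two fibres over $\Lambda$.
\end{definition}

\begin{lemma}\label{derived}
$H$ contains the derived group $G^\der$ of $G^\circ$.
\end{lemma}

\begin{proof}
Since $G(M\oplus N)\to G$ is faithfully flat, it suffices to show that
$G(N)$ is commutative. Let $f$ be the matrix of $\sigma$ on $N$, with
entries in $k(t)$. Every matrix over $k(t)$ that commutes with $f$ is an
endomorphism of $N$ and so commutes with $G(N)$. Thus $G(N)$ lies in the
double centraliser of $f$, which consists of the polynomials in $f$.
\end{proof}

\section{Hasse Invariants}\label{hassesec}

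Let $\Omega$ be an algebraic closure of $K^a((z))$, with valuation $v$
normalised by $v(z)=1$ and valuation ring $\cO$. Fix a compatible system
of roots of $z$. The ring $\cO$ has residue field $K^a$, and it contains
$\Lambda$, $K'$ and an algebraic closure $E$ of $k(t)$. It is henselian,
so $K^a$-points of smooth $\cO$-schemes lift. Since $\Omega$ is
algebraically closed, every faithfully flat $\cO$-scheme of finite
presentation has an $\cO$-point (use \cite[17.16.2]{EGA}). In particular a
surjection of smooth groups over $E$ is surjective on $\cO$-points.

\subsection{Newton Polygons in an Algebraic Group}

\begin{void}
Let $\bar G$ be a smooth affine group over $E$ with reductive identity
component, and $\rho$ a representation of dimension $r$. Fix a maximal
torus and a Borel subgroup $T\subset B\subset\bar G^\circ$. By the Cartan
decomposition, every $b\in\bar G^\circ(\Omega)$ lies in
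$\bar G^\circ(\cO)z^\mu\bar G^\circ(\cO)$ for a unique dominant
$\mu\in X_*(T)\otimes\QQ$, which we call the \emph{type} of $b$.

Every component $\gamma$ of $\bar G$ contains an $E$-point $\dot\gamma$
normalising $B$ and $T$, and through it $\gamma$ acts on the dominant
cocharacters. If $\gamma$ has order $n$ put
\[ \mu_\gamma\isbydef\frac1n\big(\mu+\gamma\mu+\cdots+\gamma^{n-1}\mu\big). \]
Let $\nu_\gamma$ be the polygon with slopes
$\langle\chi,\mu_\gamma\rangle$, where $\chi$ runs through the weights of
$\rho$ with their multiplicities. The first part of the next Lemma is a
form of Mazur's inequality (\emph{cf.} \cite{RR}).
\end{void}

\begin{lemma}\label{mazur}
Let $b$ have type $\mu$ and let $g$ be an $\cO$-point of the component
$\gamma$.
\begin{enumerate}
\item[i.] The Newton polygon of $\rho(bg)$ lies on or above $\nu_\gamma$.
\item[ii.] There is a $g'\in\bar G^\der(\cO)$ such that $\rho(bgg')$ has
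 Newton polygon $\nu_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b=b_1z^\mu b_2$ with $b_1,b_2\in\bar G^\circ(\cO)$. Conjugating by
$b_1$ and replacing $g$ by $b_2gb_1$, we may assume that $b=z^\mu$.

\emph{One.} We have
\[ (z^\mu g)^n=z^\mu\,(gz^\mu g^{-1})\cdots(g^{n-1}z^\mu g^{1-n})\,g^n. \]
Here $g^n\in\bar G^\circ(\cO)$, and $g^jz^\mu g^{-j}$ is conjugate to
$z^{\gamma^j\mu}$ under $\bar G^\circ(\cO)$. Take a simple sub-quotient of
the restriction of $\wedge^i\rho$ to $\bar G^\circ$, with lowest weight
$\chi$. Since $\gamma^j\mu$ is dominant, $g^jz^\mu g^{-j}$ acts on it by a
matrix with entries of valuation at least $\langle\chi,\gamma^j\mu\rangle$.
So the eigenvalues of $(z^\mu g)^n$ on it have valuation at least
$n\langle\chi,\mu_\gamma\rangle\geq n\nu_\gamma(i)$. Thus all eigenvalues
of $z^\mu g$ on $\wedge^i\rho$ have valuation at least $\nu_\gamma(i)$,
which is the assertion.

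\emph{Two.} As $\bar G^\circ(\cO)=T(\cO)\bar G^\der(\cO)$, we can choose
$g'$ with $gg'\in T(\cO)\dot\gamma$. Since $\dot\gamma^n\in T(E)$, the
element $(z^\mu gg')^n$ then lies in $z^{n\mu_\gamma}T(\cO)$.
\end{proof}

\subsection{The Hodge Cocharacter}

\begin{void}
Over $\cO$ the fibre functor $\omega_0$ is isomorphic to one that comes
from $E$. So $G_\cO$ and its representation on $M$ come from a smooth
group $G_E$ over $E$ and a representation of it. Let $\bar G$ be the
quotient of $G_E$ by the unipotent radical of $G_E^\circ$. Filter the
representation by the successive invariants of that radical and let $\rho$
be the resulting graded representation of $\bar G$. Passing to $\rho$ does
not change characteristic polynomials.

By \ref{labels} the components of $G_\cO$ and of $\cT_\cO$ are labelled by
$\Pi$. Choose $g_1\in\cT(\cO)$ in the component labelled $1$. Then
$b=Sg_1$ lies in $G^\circ(\Omega)$.
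\end{void}

\begin{definition}\label{hodgecochar}
The \emph{Hodge cocharacter} $\mu$ of $M$ is the type of the image of $b$
in $\bar G^\circ(\Omega)$. For $\gamma\in\Pi$ we write $\nu_\gamma$ for
the polygon of $\mu_\gamma$ on $\rho$.
\end{definition}

The type does not depend on $g_1$, which is unique up to $G^\circ(\cO)$.

\begin{lemma}\label{reductive}
If $G^\circ$ is reductive then $\nu_1$ is the Hodge polygon of $M$, and
$\nu_\gamma=\nu_1$ if and only if $\gamma\mu=\mu$.
\end{lemma}

\begin{proof}
In this case $\bar G=G_E$, and $S$, $b$ and $\rho(z^\mu)$ have the same
elementary divisors over $\cO$. The sum of the squares of the slopes is a
quadratic form on $X_*(T)\otimes\QQ$. It is invariant under $\gamma$, and
positive definite because $\rho$ is faithful. An average of vectors of the
same length is shorter than they are, unless they all coincide.
\end{proof}

\begin{proposition}\label{hasse}
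The polygon $\nu_\gamma$ depends only on the conjugacy class of $\gamma$.
There is a regular function $\Ha$ on $\cT_K$ such that
\begin{enumerate}
\item[i.] $\Ha$ does not vanish identically on any irreducible component
 of an $H$-orbit in $\cT_K(K^a)$;
\item[ii.] for primitive $x$ in a dense open subset of $X$, if
 $\Ha(x,\bar U_x)\neq0$ then the Newton polygon at $x$ is $\nu_\gamma$,
 where $[\gamma]$ is the Frobenius class of $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\gamma$. The coordinate ring of $\cT_{[\gamma]}$ is a noetherian
domain in which $z$ is prime. The function $a_i(g)=\tr\wedge^i(Sg)$ is
regular on $\cT_{[\gamma]}$ after inverting $z$. If it is not zero, write
\begin{equation}\label{leading}
 a_i=z^{n_i}a_i'
\end{equation}
with $a'_i$ regular and non-zero modulo $z$; otherwise put $n_i=\infty$.
The geometric components of the special fibre of $\cT_{[\gamma]}$ are
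conjugate over $K$, so $a_i'$ vanishes identically on none of them.

If $g\in\cT(\cO)$ has label $\gamma$ then $Sg=b\,(g_1^{-1}g)$, and
$g_1^{-1}g\in G(\cO)$ has label $\gamma$. So Lemma \ref{mazur} applies to
$Sg$. Taking for $g$ a lift of a point where $a_i'\neq0$, its first part
gives $n_i\geq\nu_\gamma(i)$.

Now take any $\bar g\in\cT_K(K^a)$ with label $\gamma$ and a lift $g$.
The second part of the Lemma gives a $g'\in G^\der(\cO)$ with
$v(a_i(gg'))=\nu_\gamma(i)$ for all vertices $i$ of $\nu_\gamma$. For
these $i$ it follows that $n_i=\nu_\gamma(i)$ and that $a_i'$ is non-zero
at the reduction $\bar g\bar g'$ of $gg'$. Hence $\nu_\gamma$ is the lower
convex hull of the points $(i,n_i)$, and so depends only on $[\gamma]$.

Define $\Ha$ on the special fibre of $\cT_{[\gamma]}$ to be the product of
the $a_i'$ over the vertices $i$. By Lemma \ref{derived} the points
$\bar g$ and $\bar g\bar g'$ lie in the same component of the same
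$H$-orbit, which proves the first assertion. By Lemma \ref{special} and
paragraph \ref{labels} the identities (\ref{leading}) specialise at the
primitive $x$ with Frobenius class $[\gamma]$ in a dense open subset.
They say that $\tr\wedge^iS_d(x)$ has order at least $\nu_\gamma(i)$ at
$\theta(x)$, with equality at all vertices if $\Ha(x,\bar U_x)\neq0$.
This proves the second.
\end{proof}

\section{A Zero Estimate}\label{zerosec}

\subsection{Degrees}

\begin{void}
Choose a separating transcendence basis $u=(u_1,\ldots,u_e)$ of $K/k$.
Shrinking $X$, we assume from now on that $A=k[u,\Delta^{-1}][w]$, where
$\Delta\in k[u]$ and the minimal polynomial of $w$ has coefficients in
$k[u,\Delta^{-1}]$ and invertible discriminant. This is harmless for our
purposes, since a proper closed subset of a model has $O(q^{(e-1)d})$
points over $k_d$. Let $A_m$ be the $k$-span of the monomials of degree at
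most $m$ in the $e+2$ generators $u_i$, $\Delta^{-1}$, $w$.

Since $A$ is \'etale over $k[u]$, there is a unique $k$-algebra
homomorphism
\[ A\to A[[\eps]]=A[[\eps_1,\ldots,\eps_e]]:\ a\mapsto a(\eps) \]
with $u_i(\eps)=u_i+\eps_i$ and $a(0)=a$, the \emph{Taylor expansion}. We
extend it to $K(t)$ by treating $t$ as a constant. The order of vanishing
$\ord_xa$ at a point $x$ is the order of the series $a(\eps)(x)$. Note
that
\begin{equation}\label{constant}
 \tau^s(a)(\eps)\equiv\tau^s(a)\mod(\eps)^{q^s}
 \qquad\text{for all } a\in K(t).
\end{equation}
\end{void}

\begin{lemma}\label{degrees}
For all $m\geq1$ the following hold.
\begin{enumerate}
\item[i.] If $a\in A_m$ then the coefficient of $\eps^\beta$ in $a(\eps)$
 lies in $A_{m+c|\beta|}$.
\item[ii.] If $a\in A_m$ is non-zero then
 $\sum_{x\in X(k_d)}\ord_xa\leq c\,m\,q^{(e-1)d}$.
\item[iii.] A non-zero polynomial in $t$ with coefficients in $A_m$ does
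 not vanish at $t=\theta^{q^n}$ if $q^n>c\,m$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{One.} It suffices to treat the generators $\Delta^{-1}$ and $w$.
They satisfy two equations over $k[u]$ with invertible Jacobian. Expanding
these equations expresses their Taylor coefficients of order
$|\beta|>0$ as combinations, with coefficients of bounded degree, of
products of Taylor coefficients of positive order. Each product has total
order at most $|\beta|$, and has at least two factors if the order is
$|\beta|$. By induction the coefficients of order $|\beta|$ lie in
$A_{c(2|\beta|-1)}$.

\emph{Two.} The ring $A$ is free over $k[u,\Delta^{-1}]$. Taking the norm
and clearing denominators, we see that a non-zero polynomial $a$ in $t$
with coefficients in $A_m$ divides a non-zero $a^*\in k[u,t]$ of degree at
most $cm$ in $u$. If $a\in A_m$ then $a^*\in k[u]$ and
$\ord_xa\leq\ord_{u(x)}a^*$. The fibres of $u$ have bounded size, and by
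the Schwartz--Zippel lemma with multiplicities \cite{DKSS} the orders of
$a^*$ at the points of $k_d^e$ add up to at most $\deg(a^*)\,q^{(e-1)d}$.

\emph{Three.} The minimal polynomial of $\theta$ over $k(u)$ has a
non-constant coefficient. So there is a valuation of $K$, extending that
of a prime divisor of $\PP^e$, which is negative on $\theta$. Its values
on the non-zero coefficients of $a^*\in k[u][t]$ are $O(m)$. For $q^n>cm$
the leading term of $a^*(\theta^{q^n})$ therefore has smaller valuation
than all other terms.
\end{proof}

\subsection{The Formal Solution}

\begin{void}
Fix a closed point $x_*$ of $X$, with residue field $k_*$ of degree $d_*$.
Taylor expansion at $x_*$ embeds $A[t]$ in $k_*(t)[[\eps]]$, where $z$
becomes a unit. The endomorphism $\tau$ extends continuously, with
$\tau(\eps_i)=\eps_i^q$. Since $\tau^s(S)$ is constant modulo
$(\eps)^{q^s}$, the matrices $S_s\,S_s(x_*)^{-1}$ converge (this is
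Dwork's trick). Their limit $\Psi\in\GL_r(k_*(t)[[\eps]])$ satisfies
\begin{equation}\label{psi}
 \Psi\equiv S_s\,S_s(x_*)^{-1}\mod(\eps)^{q^s}
 \qquad\text{and}\qquad S\,\tau(\Psi)=\Psi\,S(x_*).
\end{equation}
\end{void}

\begin{proposition}\label{trdeg}
Among the entries of $\Psi$ there are $h$ that are algebraically
independent over $K(t)$.
\end{proposition}

\begin{proof}
Let $N_0$ be the $k(t)$-vector space $k_*(t)^r$, with the linear
automorphism $v\mapsto S(x_*)\tau(v)$. It defines a constant object
$N=N_0\otimes_{k(t)}R$. Let $\cL\supset K(t)$ be the field of fractions of
$k_*(t)[[\eps]]$. By (\ref{psi}) the surjective linear map
\[ \psi:N\otimes\cL\to M\otimes\cL=\cL^r:\ v\otimes a\mapsto a\Psi v \]
commutes with $\sigma$. Evaluation at $\psi$, from the polynomial functions
on the $K(t)$-vector space $\Hom(N\otimes K(t),M\otimes K(t))$ to $\cL$,
therefore intertwines $\sigma$ and $\tau$. By Lemma \ref{generic} its
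kernel is a union of sub-objects in $\langle M\oplus N\rangle$. So the
closure of $\psi$ over $K(t)$ is stable under $G(M\oplus N)$, and hence
under $H_N$.

As $H_N$ acts trivially on $N$ and faithfully on $M$, and $\psi$ is
surjective, the stabiliser of $\psi$ in $H_N$ is trivial. The closure thus
has dimension at least $\dim H_N\geq h$. Finally, the entries of $\psi$
are $k_*(t)$-linear combinations of those of $\Psi$.
\end{proof}

\subsection{Orders of Vanishing}

Embed $k_*(t)$ in the algebraic closure $E$ of $k(t)$. Let $Y$ be an
$r\times r$ matrix of variables.

\begin{proposition}\label{zero}
There is a $\kappa\geq1$, depending only on $r$ and $e$, such that for
every $P\in E[u,Y]$ of degree at most $m$, with $m\geq1$, the series
$P(u,\Psi)\in E[[\eps]]$ is either zero or of order at most $c\,m^\kappa$.
\end{proposition}

\begin{proof}
The generators of $A$ and the entries of $Y$ embed $X_E\times\Mat_r$ in an
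affine space of dimension $n=e+2+r^2$. Expanding at $x_*$ and putting
$Y=\Psi$ maps the polynomials on this space to $E[[\eps]]$. The kernel is
the ideal of an irreducible variety $V$, which lies over the component
$X_*$ of $X_E$ through $x_*$. Write $\ord Q$ for the order of the image of
a polynomial $Q$. Write $\ord\fa$ for the minimum of $\ord$ on an ideal
$\fa$, and $\ord W$ for that on the ideal of an irreducible variety $W$.

We use three standard facts. An irreducible variety $W$ is the zero set of
polynomials of degree at most $\deg W$ \cite{Heintz}. If $\fa$ is generated
by polynomials of degree at most $m$, with $m\geq3$, then the irreducible
components $W_i$ of its zero set satisfy $\sum\deg W_i\leq m^n$
\cite{Heintz}. And the $m^n$-th power of any element of the radical of
$\fa$ lies in $\fa$ \cite{Kollar}. Applying the last to a product of
elements of minimal order in the ideals of the $W_i$ gives
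\begin{equation}\label{nullst}
 \ord\fa\leq m^n\sum_i\ord W_i .
\end{equation}

\emph{Claim:} there is a $\kappa'\geq 1$, depending only on $n$, with
$\ord W\leq c\,(\deg W)^{\kappa'}$ for all irreducible $W\subsetneq V$.

The Proposition follows from the Claim and (\ref{nullst}), applied to the
ideal generated by $P$ and the ideal of $V$.

We prove the Claim by induction on $\dim W$. If $W$ does not dominate
$X_*$ then a non-zero polynomial in $u$ of degree at most $\deg W$
vanishes on $W$, and so $\ord W\leq\deg W$. Assume then that $W$ dominates
$X_*$ and that $\ord W>0$. Note that $\ord W$ is finite, since $W\neq V$.

Let $\cO_*$ be the local ring of $X_*$ at $x_*$, and $\varphi$ the
$E$-linear endomorphism of $\cO_*$ and of $E[[\eps]]$ that extends
$\tau^{d_*}$. It is flat, since $X$ is smooth. Extend it to $\cO_*[Y]$ by
\[ \varphi(Y)\isbydef S_{d_*}^{-1}\,Y\,S_{d_*}(x_*). \]
By (\ref{psi}) evaluation at $\Psi$ commutes with $\varphi$, so that
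$\ord\varphi(Q)=q^{d_*}\ord Q$.

Let $\fp\subset\cO_*[Y]$ be the prime ideal of $W$, and suppose that
$\varphi(\fp)\subset\fp$. Since $\fp\cap\cO_*=0$, the part $\fp_D$ of
degree at most $D$ is a saturated submodule of the free module
$\cO_*[Y]_D$ of all polynomials of degree at most $D$. The linearisation
of $\varphi$ is an isomorphism
$\cO_*\otimes_\varphi\cO_*[Y]_D\to\cO_*[Y]_D$. By flatness the image of
$\cO_*\otimes_\varphi\fp_D$ is saturated and has the same rank as $\fp_D$.
It is contained in $\fp_D$, hence equal to it. So $\varphi(\fp)$ generates
$\fp$ and $\ord W=q^{d_*}\ord W$, which is absurd.

Thus $\varphi(\fp)\not\subset\fp$. Choose equations for $W$ of degree at
most $\deg W$. They generate an ideal with radical $\fp$, so one of them,
say $Q$, has $\varphi(Q)\notin\fp$. Multiplying $\varphi(Q)$ by the
$(\deg W)$-th power of a fixed denominator, which is a unit of $\cO_*$, we
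get a polynomial of degree at most $c\deg W$. Together with the equations
of $W$ it generates an ideal $\fa$ with $\ord\fa\geq\ord W$ whose zero set
is strictly contained in $W$. Now (\ref{nullst}) shows that if the Claim
holds in smaller dimension with exponent $\kappa'$, then it holds for $W$
with exponent $n(\kappa'+1)$. There are at most $n$ such steps.
\end{proof}

\section{Frobenius Modulo the Characteristic}\label{countsec}

\subsection{Statement}

Let $Z\subset X\times\Mat_r$ be a reduced closed subscheme, defined over
$k$. Take its closure in $\PP^{e+2}\times\PP^{r^2}$, and let $\deg Z$ be
the sum of the degrees of the geometric irreducible components in the
Segre embedding.

\begin{theorem}\label{count}
There is a $\delta_0>0$, depending only on $r$ and $e$, such that for
every $d$ and every $Z$ with $\dim Z<e+h$,
\[ \#\big\{x\in X(k_d)\text{ primitive}:(x,\bar U_x)\in Z\big\}
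 \ \leq\ c\,(\deg Z)\,q^{(e-\delta_0)d}. \]
\end{theorem}

The constant does not depend on $Z$, which will matter since our $Z$ will
vary with $d$. The hypothesis on $Z$ enters only through the following
bound.

\begin{lemma}\label{hilbert}
Let $\dim Z<e+h$, and let $a$ and $D$ be positive integers. The polynomials
in $Y$ of degree at most $D$ with coefficients in $A_{aD}$ restrict to a
space of functions on $Z$ of dimension at most
$c\,(\deg Z)\,a^eD^{e+h-1}$ over $k$.
\end{lemma}

\begin{proof}
We may treat the geometric components separately; let $Z$ be one, of
dimension $n$. Embed its closure $\bar Z$ by the line bundle of bidegree
$(a,1)$. With $\xi_1$ and $\xi_2$ the two hyperplane classes, the image
has degree $(a\xi_1+\xi_2)^n\cdot\bar Z$. This is at most $a^e\deg Z$,
because $\xi_1^{e+1}\cdot\bar Z=0$. Our polynomials come from forms of
degree $D$ in this embedding. By \cite{Chardin} the Hilbert function at
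$D$ of an $n$-dimensional projective variety is at most its degree times
$\binom{D+n}{n}$.
\end{proof}

\subsection{Jets}

In the proof of the Theorem we may assume that $d$ is large. Put
\[ \eta=\frac1{4e+r^2+4\kappa+2},\qquad D=q^{\lfloor\eta d\rfloor},
 \qquad n=d-1. \]
Call a polynomial $P(u,Y)$ \emph{admissible} if its degree is at most
$D^4$ in $u$ and at most $D$ in $Y$.

\begin{void}\label{jets}
Choose $\ell\geq0$ such that $z^\ell S$ and $z^\ell S^{-1}$ have entries
in $A[t]$, and put $\zeta_s=\prod_{0\leq i<s}\tau^i(z)^\ell$. Then
$\zeta_s$ and the entries of $\zeta_sS_s^{\pm1}$ are polynomials in $t$ of
degree at most $cs$ with coefficients in $A_{cq^s}$. For an admissible
monomial $P$ define
\[ J_sP\isbydef\big(\zeta_s(\eps)\,\zeta_s\big)^D\,
 P\big(u+\eps,\ S_s(\eps)S_s^{-1}Y\big)\mod(\eps)^{q^s}, \]
and extend $J_s$ linearly to admissible polynomials with coefficients in
any $k$-algebra. By Lemma \ref{degrees}, for a monomial $P$ every
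coefficient of $J_sP$ is a polynomial of degree at most $D$ in $Y$ and at
most $cDs$ in $t$, with coefficients in $A_{D^4+cDq^s}$.
\end{void}

\begin{void}\label{taylor}
We shall indicate the substitution $t=\theta^{q^n}$ by a tilde. The element
$\tilde\zeta_n\in A$ is non-zero, and $\tilde S_n$ is an invertible matrix
over $A'=A[\tilde\zeta_n^{-1}]$. Let $s\leq n$. By (\ref{constant}) both
$\theta^{q^n}$ and $\tau^s(S_{n-s})$ have constant Taylor expansion modulo
$(\eps)^{q^s}$. Since $S_n=S_s\,\tau^s(S_{n-s})$, it follows that
\[ \tilde S_n(\eps)\equiv
 \big(S_s(\eps)S_s^{-1}\big)\big|_{t=\theta^{q^n}}\ \tilde S_n
 \mod(\eps)^{q^s}. \]
Consequently, if $P$ is admissible with coefficients in $K^{q^n}$, then
\emph{the value of $J_sP$ at $t=\theta^{q^n}$ and $Y=\tilde S_n$ is the
Taylor expansion of $P(u,\tilde S_n)$ modulo $(\eps)^{q^s}$}, up to a unit
of $A'[[\eps]]$ that does not depend on $P$.
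\end{void}

\begin{lemma}\label{independent}
There is a set $\cB$ of at least $D^{4e+h}/c$ admissible monomials whose
values at $Y=\tilde S_n$ are linearly independent over $K^{q^n}$.
\end{lemma}

\begin{proof}
Choose $h$ entries of $Y$ as in Proposition \ref{trdeg}, and let $\cB_0$
be the set of admissible monomials in $u$ and these entries. Its
cardinality lies between $D^{4e+h}/c$ and $cD^{4e+h}$. The values of these
monomials at $Y=\Psi$ are linearly independent over $E$. By Proposition
\ref{zero} they remain so modulo $(\eps)^{q^s}$, for some $s$ with
$q^s\leq cD^{4\kappa}$. Note that $s\leq n$.

Put $Y=1$ in $J_sP$ for all $P\in\cB_0$. The coefficients of the resulting
truncated series form a matrix over $A[t]$ with rows indexed by $\cB_0$.
By (\ref{psi}) the series specialise at $x_*$ to the $P(u,\Psi)$, up to a
common unit. So the matrix has a non-zero minor of size $\#\cB_0$. By
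\ref{jets} this minor is a polynomial in $t$ with coefficients in $A_m$,
where
\[ m\leq cD^{4e+h+4\kappa+1}\leq c\,q^{(1-\eta)d}. \]
By Lemma \ref{degrees} it does not vanish at $t=\theta^{q^n}$.

Thus on admissible polynomials with coefficients in $K$, the $K$-linear
map $J_s$ evaluated at $t=\theta^{q^n}$ and $Y=1$ has rank at least
$\#\cB_0$. The substitution $P(u,Y)\mapsto P(u,Y\tilde S_n)$ is an
automorphism of this space of polynomials, so the rank is the same if we
evaluate at $Y=\tilde S_n$ instead. Let $\cB$ consist of $\#\cB_0$
admissible monomials whose images under the latter map are independent
over $K$. By \ref{taylor} it has the required property.
\end{proof}

\subsection{The Auxiliary Function}

\begin{proof}[Proof of Theorem \ref{count}]
We show that $\delta_0=\eta/e$ will do. Since $\#X(k_d)\leq cq^{ed}$, we
may assume that $1\leq\deg Z\leq D$. Now choose $s$ with $q^s=D^3$, and
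put
\[ D_1=\big\lceil c_1D^3(\deg Z/D)^{1/e}\big\rceil, \]
with a constant $c_1$ to be fixed shortly. As $d$ is large, $s\leq n$ and
$D_1\leq D^4\leq q^n$. With new variables $y=(y_1,\ldots,y_e)$, consider
the polynomials
\[ P=\sum_{Q\in\cB}p_Q(y)\,Q(u,Y),\qquad p_Q\in k[y],\quad
 \deg p_Q\leq D_1. \]
They form a $k$-vector space of dimension at least
\[ D_1^eD^{4e+h}/c\ \geq\ c_1^e\,(\deg Z)\,D^{7e+h-1}/c. \]

The truncated series $J_sP$ has at most $D^{3e}$ coefficients, each in
$A[t,y,Y]$. Apply to them the $k$-algebra homomorphism
\[ \iota:A[t,y,Y]\to A[Y],\qquad
 \iota|_A=\tau,\quad\iota(t)=\theta,\quad\iota(y)=u,\quad\iota(Y)=Y. \]
By \ref{jets} the results have degree at most $D$ in $Y$ and coefficients
in $A_{cD^4}$. By Lemma \ref{hilbert}, asking that they all vanish on $Z$
imposes at most
\[ D^{3e}\cdot c\,(\deg Z)\,D^{3e}D^{e+h-1}=c\,(\deg Z)\,D^{7e+h-1} \]
linear conditions on $P$. None of these constants $c$ depends on $c_1$. So
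we can fix $c_1$ such that some non-zero $P$ satisfies the conditions. Put
\[ F\isbydef\tilde\zeta_n^{\,D}\sum_{Q\in\cB}
 p_Q(u^{q^n})\,Q(u,\tilde S_n). \]
By Lemma \ref{independent} we have $F\neq0$. Both $\tilde\zeta_n$ and the
entries of $\tilde\zeta_n\tilde S_n$ lie in $A_{cnq^n}$, hence
\[ F\in A_m\quad\text{with}\quad m\leq c\,q^n(D_1+nD). \]

\emph{Claim:} if $x\in X(k_d)$ is primitive and $(x,\bar U_x)\in Z$, then
$F$ vanishes to order at least $D^3$ at the image $x'$ of $x$ under the
$q$-th power map.

Indeed $a(x')=\tau(a)(x)$ for all $a\in A$, and since $n+1=d$ we have
\[ \theta^{q^n}(x')=\theta(x)\quad\text{and}\quad u^{q^n}(x')=u(x). \]
Therefore $\tilde\zeta_n(x')=\prod_{0<i<d}(\theta(x)-\theta(x)^{q^i})^\ell$,
which is non-zero because $x$ is primitive, and $\tilde S_n(x')=\bar U_x$.
So by \ref{taylor} the Taylor expansion of $F$ at $x'$ is, modulo
$(\eps)^{D^3}$ and up to a unit, the value of $\iota(J_sP)$ at
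$(x,\bar U_x)$. That value is zero by the choice of $P$, whence the Claim.

The map $x\mapsto x'$ is injective. By Lemma \ref{degrees} the number of
points $x$ is thus at most
\[ \frac{c\,m\,q^{(e-1)d}}{D^3}\ \leq\
 c\,q^{ed}\Big(\Big(\frac{\deg Z}{D}\Big)^{1/e}+\frac d{D^2}\Big)
 \ \leq\ c\,(\deg Z)\,q^{(e-\eta/e)d}.\qedhere \]
\end{proof}

\section{Ordinary Reduction}\label{mainsec}

Put $\delta=\min(\delta_0/2,\,1/2)$. This depends only on $r$ and $e$.

\subsection{A Chebotarev Theorem at the Characteristic}

\begin{theorem}\label{chebotarev}
Let $\phi$ be a regular function on $\cT_K$ that does not vanish
identically on any irreducible component of an $H$-orbit in $\cT_K(K^a)$.
Then all but $O(q^{(e-\delta)d})$ points $x\in X(k_d)$ are primitive and
satisfy $\phi(x,\bar U_x)\neq0$.
\end{theorem}

\begin{proof}
A point that is not primitive is a zero of $\theta^{q^j}-\theta$ for some
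$j$ with $1\leq j\leq d/2$. By Lemma \ref{degrees} there are
$O(q^{(e-1/2)d})$ of these. We may also discard the points outside any
fixed dense open subset.

Choose a constant object $N$ with $H=H_N$, and let $f\in\GL_{r'}(k(t))$ be
its matrix. For $M\oplus N$ the role of $\bar U_x$ is played by the pair
$(\bar U_x,f(\theta(x))^{d-1})$. Let
\[ Z'\subset\cT(M\oplus N)_K\subset\GL_r\times\GL_{r'} \]
be the zero locus of $\phi$. The non-empty geometric fibres of
$\cT(M\oplus N)_K\to\GL_{r'}$ are $H$-orbits in $\cT_K$. So the fibres of
$Z'\to\GL_{r'}$ have dimension less than $h$; if $h=0$ this means that
they are empty.

Fix polynomial equations for $Z'$ with coefficients in $A$, and use them
to extend $Z'$ to a closed subscheme of $X\times\GL_r\times\GL_{r'}$. The
dimension of the fibres is a constructible function. Hence there is a
dense open $X'\subset X$ such that all fibres of $Z'$ over
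$X'\times\GL_{r'}$ have dimension less than $h$. Shrink $X'$ so that
$f(\theta)$ is regular and invertible on it, and so that Lemma
\ref{special} applies there to the equations of $\cT(M\oplus N)_K$.

Let $Z_d$ be the closure in $X\times\Mat_r$ of
\[ \big\{(x,Y)\in X'\times\GL_r:
 \big(x,Y,f(\theta(x))^{d-1}\big)\in Z'\big\}. \]
It has dimension less than $e+h$. It is a union of irreducible components
of the zero set of polynomials of degree $O(d)$, so by B\'ezout's
inequality $\deg Z_d=O(d^{\,e+2+r^2})$. And it contains $(x,\bar U_x)$ for
every primitive $x\in X'(k_d)$ with $\phi(x,\bar U_x)=0$. Now apply
Theorem \ref{count}.
\end{proof}

\subsection{The Newton Polygon at Almost Every Point}

Recall that $\Pi=\Gal(K'/K)$ is the group of components of $G$, and that
the polygons $\nu_\gamma$ were defined in \ref{hodgecochar}.

\begin{theorem}\label{main}
Let $M$ be any $t$-motif over $K$. For all but $O(q^{(e-\delta)d})$ closed
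points $x\in X$ of degree $d$, the Newton polygon of $M$ at $x$ is
$\nu_\gamma$, where $\gamma\in\Pi$ is a Frobenius element of $x$.
\end{theorem}

\begin{corollary}\label{serre}
Assume that $M$ is semisimple with separable endomorphism algebra, or more
generally that $G^\circ$ is reductive.
\begin{enumerate}
\item[i.] $M_{K'}$ is ordinary at all but $O(q^{(e-\delta)d})$ closed
 points of degree $d$ of any model of $K'$.
\item[ii.] The closed points of $X$ at which $M$ is ordinary have
 Dirichlet density
 \[ \frac{\#\{\gamma\in\Pi:\gamma\mu=\mu\}}{\#\Pi}\ >\ 0. \]
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of the Theorem]
Apply Theorem \ref{chebotarev} to the function $\Ha$ of Proposition
\ref{hasse}.
\end{proof}

\begin{proof}[Proof of the Corollary]
By Theorem \ref{stalder} the first hypothesis implies the second, and the
group of $M_{K'}$ is connected and reductive. The Theorem and Lemma
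\ref{reductive} then give the first statement. Over $K$ they show that,
outside a set of Dirichlet density zero, $x$ is ordinary if and only if
its Frobenius elements fix $\mu$. The second statement thus follows from
the Chebotarev theorem for $K'/K$.
\end{proof}

\begin{example}
Let $K=k(\theta)$ and let $M$ have rank two, Hodge slopes $0$ and $j>0$,
and connected reductive Galois group. The trace of Frobenius at a prime
$\fp$ of $k[t]$ is a polynomial $a_\fp\in k[t]$, and $M$ is ordinary at
$\fp$ precisely when $\fp\nmid a_\fp$. So, however large $j$ is, only
$O(q^{(1-\delta)d})$ of the roughly $q^d/d$ primes of degree $d$ divide
their own trace. The case $j=11$ is the counterpart of the question on
Ramanujan's $\Delta$.
\end{example}

\begin{example}
Semisimplicity is needed in the Corollary. The $t$-motif with
$S=\left(\begin{smallmatrix}z&1\\0&z\end{smallmatrix}\right)$ has Hodge
slopes $0,2$, while its Newton slopes are $1,1$ everywhere.

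So is separability. Let $q$ be even and $\theta^{1/2}\in K$, and take
$M=K[t^{1/2}]$ with $\sigma(m)=(t^{1/2}-\theta^{1/2})\tau(m)$. The Hodge
slopes are $0,1$. The square of the Frobenius at a point $x$ of degree $d$
is the scalar $\prod_{0\leq i<d}(t-\theta(x)^{q^i})$, so the Newton slopes
are $\frac12,\frac12$ everywhere. In particular $M$ is simple, and it is
nowhere ordinary. Theorem \ref{main} covers both examples, with $\nu_1$
different from the Hodge polygon.
\end{example}

\end{document}
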